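\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title[Multiple steady states and oscillations]{Multiple steady states and spontaneous oscillations for the Boltzmann equation with nearly specular walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q20, 82C40; Secondary 35B10, 76P05}
\keywords{Boltzmann equation, rotational local Maxwellian, Maxwell boundary condition, non-uniqueness, time-periodic solution}

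\begin{abstract}
We consider the hard sphere Boltzmann equation with the Maxwell boundary condition, for time-independent wall temperatures and velocities of arbitrary size. We prove that, at every Knudsen number, the mass need not determine the steady state and a solution need not converge to a steady state. The flow between two coaxial cylinders can have two stable steady states, and a convex container can sustain a time-periodic flow. In a convex container at rest, we construct a stable steady state for every wall temperature profile. These results hold for small accommodation coefficient. They follow from a reduction of the equation to an explicit ordinary differential equation on the family of rotational local Maxwellians.
\end{abstract}

\maketitle

\section{Introduction}
The distribution $F(t,x,v)$ of a dilute gas of hard spheres in a container $\Omega$ obeys the Boltzmann equation
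\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=Q(F,F).
\end{equation}
We use the symmetric form $Q(f,g)=Q^+(f,g)-\frac12(f\nu[g]+g\nu[f])$, where
\[
Q^+(f,g)=\frac1{4\pi}\int_{\R^3}\int_{\mathbb S^2}|v-v_*|f(v')g(v_*')\,d\sigma dv_*,\qquad
\nu[g]=\int_{\R^3}|v-v_*|g(v_*)\,dv_*,
\]
and $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. Multiplying $Q$ by a constant amounts to multiplying $F$ by it. The total mass $m$ therefore plays the role of the inverse Knudsen number. It is arbitrary throughout this paper.

When the wall is at rest at a uniform temperature, the $H$-theorem singles out one equilibrium for each mass. When the wall is heated unevenly or slides along itself, no such principle is available. It is then a basic question whether the steady state of given mass is unique, and whether solutions converge to it. We answer both questions in the negative, at every Knudsen number.

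Positive answers are known for wall data close to constants. Esposito, Guo, Kim and Marra \cite{EGKM} constructed an exponentially stable steady state for diffuse reflection with a small temperature variation. This was extended to soft potentials in \cite{DHWZ} and to Maxwell boundary conditions in \cite{Medina}. Plane Couette flow with small shear is treated in \cite{DLY,CZ}. For large data, Arkeryd and Nouri obtained $L^1$ steady solutions by compactness (see for instance \cite{AN0}), without information on uniqueness or stability. The uniqueness question is studied for a one-dimensional BGK model in \cite{CELMM}.

The multiplicity results known to us concern small Knudsen numbers and come from fluid dynamics. Arkeryd and Nouri \cite{AN1,AN2} found multiple solutions and a bifurcation between two cylinders with prescribed incoming data. Arkeryd, Esposito, Marra and Nouri \cite{AEMN} constructed B\'enard rolls under gravity. We know of no published example with reflecting walls and no external force, of none at an arbitrary Knudsen number, and of none in which steady walls drive a time-periodic solution.

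Our starting point is the work of Kim and Yun \cite{KY}. They showed that specular reflection in a convex analytic domain of revolution makes every rotational local Maxwellian stable, however fast it rotates. Their key observation is that a shift in velocity makes the coercivity of the linearized operator uniform in $x$. Conservation of angular momentum then removes the last macroscopic mode, and Guo's $L^2$-$L^\infty$ framework \cite{Guo} applies. We regard these Maxwellians as an attracting family and let a small fraction of the particles accommodate to the wall. The solution then drifts slowly along the family. The drift is nonlinear, because centrifugal force decides which parts of the wall the gas touches. This feedback causes both bistability and oscillation.

There are two main difficulties. First, the temperature and the angular velocity change by large amounts. We therefore need linear decay uniformly over the family, in a space with heavy Gaussian tails. Secondly, a small accommodation coefficient is not a small perturbation in $L^\infty$, since a nearly grazing particle hits the wall many times. We use a weight that degenerates at grazing velocities, and we separate a grazing layer whose collisional effect is small.

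Section 2 collects geometric and collisional estimates. Sections 3 and 4 prove linear decay under specular reflection. Section 5 carries out the reduction. The appendix analyses the reduced equation.

\subsection{Domain and characteristics}
Put $r=(x_1^2+x_2^2)^{1/2}$, and let $n(x)$ be the outward normal.

\smallskip\noindent{\bf Geometric assumption $(\mathcal A)$.} The domain is of one of the following two types.
\begin{itemize}
\item[$(\mathcal A1)$] $\Omega=\{\xi<0\}\subset\R^3$ is bounded, $\xi$ is smooth, and $\nabla^2\xi$ is positive definite on $\bar\Omega$.
\item[$(\mathcal A2)$] $\Omega=\{R_1<r<R_2\}\subset\R^2\times(\R/H\mathbb Z)$, where $R_1,H>0$.
\end{itemize}
With $\hat v=v/|v|$, define $\vartheta(x,v)\geq0$ in the two cases by
\[
c_\Omega\vartheta^2=\xi^2+(\hat v\cdot\nabla\xi)^2-2\xi\,\hat v\cdot\nabla^2\xi\,\hat v,\qquad
c_\Omega\vartheta^2=R_2^2(\hat v_1^2+\hat v_2^2)-(x_1\hat v_2-x_2\hat v_1)^2,
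\]
where $c_\Omega$ is chosen so that $\vartheta\le1$. Let $\cO$ be the set of $(x,v)\in\bar\Omega\times(\R^3\setminus\{0\})$ with $\vartheta>0$. In case $(\mathcal A2)$ we also remove the points whose line is tangent to the inner cylinder.

Let $Rv=v-2(v\cdot n)n$. For $z=(x,v)\in\cO$, let $Z_s=(X_s,V_s)$, $s\ge0$, be the backward specular trajectory with $Z_0=z$. Its reflection times are $0\le s_1<s_2<\cdots$. We take it left continuous in $s$, so that $Z_{s_k}\in\gamma_-=\{x\in\partial\Omega,\ v\cdot n<0\}$.

\subsection{Boundary conditions and conservation laws}
The wall data are continuous functions on $\partial\Omega$: a temperature $T_w>0$, a tangential velocity $u_w$, and a profile $0<a\le1$. The accommodation coefficient is $\alpha a(x)$. On $\gamma_-$ we impose
\begin{equation}\label{BC}
F=(1-\alpha a)F\circ R+\alpha aM_wJ[F],
\end{equation}
where
\[
J[F]=\int_{v\cdot n>0}F\,v\cdot n\,dv,\qquad M_w=\frac{1}{2\pi T_w^2}\,e^{-|v-u_w|^2/2T_w}.
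\]

Let $\mathcal R$ be the space of infinitesimal rigid motions tangent to $\partial\Omega$, with basis $k_1,\dots,k_d$. In case $(\mathcal A1)$, $d=3$ for a ball, $d=1$ for any other domain of revolution, and $d=0$ otherwise. In case $(\mathcal A2)$ a basis is $e_3\times x,\ e_3$. Put
\[
\chi=(1,k_1\cdot v,\dots,k_d\cdot v,\tfrac12|v|^2),\qquad \pi F=\iint\chi F\,dxdv .
\]
The rotational local Maxwellians are the functions $e^{\zeta\cdot\chi}$ whose last coefficient is negative, that is,
\begin{equation}\label{RLM}
M=\frac{\rho(x)}{(2\pi T)^{3/2}}e^{-|v-u(x)|^2/2T},\qquad u\in\mathcal R,\quad \rho=\rho_0e^{|u|^2/2T}.
\end{equation}
They solve \eqref{BE} and \eqref{BC} when $\alpha=0$. The map $\zeta\mapsto\pi e^{\zeta\cdot\chi}$ is the gradient of a function with positive definite Hessian, so it is a diffeomorphism onto an open set $\cP$. We write $M_p$ for the Maxwellian with $\pi M_p=p$, and $\cP_m$ for the part of $\cP$ with mass $m$.

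By Green's formula, solutions satisfy
\begin{equation}\label{bal}
\frac{d}{dt}\pi F=\alpha\cB[F],\qquad
\cB[F]=\int_{\partial\Omega}a\int_{v\cdot n>0}(\chi_w-\chi)F\,v\cdot n\,dvdS,
\end{equation}
where $\chi_w=\int_{v\cdot n<0}\chi M_w|v\cdot n|dv$. The \emph{reduced field} $G(p)=\cB[M_p]$ is explicit. With $j=\rho\sqrt{T/2\pi}$,
\begin{equation}\label{G}
G(p)=\int_{\partial\Omega}aj\,\Big(0,\ \big(k_i\cdot(u_w-u)\big)_{i\le d},\ 2(T_w-T)+\tfrac12(|u_w|^2-|u|^2)\Big)dS .
\end{equation}
It is tangent to $\cP_m$. A zero of $G$ is a \emph{sink} if all eigenvalues of $DG$ on the tangent space of $\cP_m$ have negative real part, and a \emph{source} if they all have positive real part.

\subsection{Main results}
For $\theta,\kappa>0$ and $\la v\ra=(1+|v|^2)^{1/2}$, define
\[
W=\la v\ra^3e^{\theta|v|^2},\qquad w=W\vartheta^\kappa,\qquad \|f\|=\sup_{\cO}w|f| .
\]
Let $\mathcal X$ be the Banach space of Borel functions on $\cO$ with finite norm. A \emph{solution} is a Borel function, locally bounded in time with values in $\mathcal X$, which satisfies \eqref{BE} in integral form along each free flight, and \eqref{BC} after the initial time. A steady solution $F_*$ is \emph{stable} if every $F_0\ge0$ of the same mass with $\|F_0-F_*\|$ small generates a global solution with
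\begin{equation}\label{stable}
\|F(t)-F_*\|\le Ce^{-\lambda\alpha t}\|F_0-F_*\|\qquad\text{for some }C,\lambda>0.
\end{equation}

\begin{theorem}\label{Main}
Let $m>0$. In each of the following cases, fix $\theta,\kappa$ small enough. Then the conclusion holds for all sufficiently small $\alpha>0$, with nonnegative solutions of mass $m$.

$(1)$ \emph{Non-uniqueness.} Assume $(\mathcal A2)$ with $R_1\ge0.95R_2$ and $a=T_w=1$. Let the inner cylinder be at rest and the outer one rotate with a sufficiently large angular velocity $\varpi_2$. Then there are two distinct stable steady solutions, each within $O(\alpha^\kappa)$ of a Maxwellian \eqref{RLM}. The temperature of one Maxwellian tends to $1$ as $\varpi_2\to\infty$, and that of the other is at least $c\varpi_2^2$.

$(2)$ \emph{Oscillation.} Let $\Omega$ be any domain of revolution of type $(\mathcal A1)$ other than a ball. There are smooth time-independent data $a,T_w,u_w$ for which \eqref{BE}, \eqref{BC} has a nonconstant time-periodic solution. Moreover, given a uniform Maxwellian at rest, no solution starting close to it converges as $t\to\infty$.

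$(3)$ \emph{Large wall data.} Assume $(\mathcal A1)$, and either $u_w=0$ or $d=0$. The wall data are otherwise arbitrary. Then there is a stable steady solution within $O(\alpha^\kappa)$ of the uniform Maxwellian at rest with temperature
\[
T_*=\int_{\partial\Omega}a\big(T_w+\tfrac14|u_w|^2\big)dS\Big/\int_{\partial\Omega}a\,dS .
\]

$(4)$ \emph{Velocity inversion.} Assume $(\mathcal A2)$ and $a=T_w=1$. Let the outer cylinder be at rest and the inner one rotate with any angular velocity $\varpi_1>0$. Then there is a stable steady solution with mean azimuthal velocity $\varpi_*r+O(\alpha^\kappa)$, where $\varpi_*>0$. In particular, the gas moves faster at the resting wall than at the moving one.
\end{theorem}

Theorem \ref{Main} is deduced in the appendix from the following reduction.

\begin{theorem}\label{Red}
Assume $(\mathcal A)$. Fix the wall data, a compact set $\cK\subset\cP_m$, and sufficiently small $\theta,\kappa$. There are $\delta,\alpha_0,\lambda,C>0$ such that the following holds for $0<\alpha\le\alpha_0$ and all $F_0\geq0$ with $\pi F_0\in\cK$ and $\|F_0-M_{\pi F_0}\|\le\delta$.

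$(1)$ There is a global solution $F\geq0$ with $F(0)=F_0$ such that, with $p(t)=\pi F(t)$,
\begin{equation}\label{tube}
\|F(t)-M_{p(t)}\|\le C\big(e^{-\lambda t}\|F_0-M_{p(0)}\|+\alpha^\kappa\big).
\end{equation}
It is the only solution satisfying \eqref{tube}. If $\bar p'=G(\bar p)$ and $\bar p(0)=p(0)$, then for every $\Sigma>0$,
\begin{equation}\label{avg}
|p(t)-\bar p(\alpha t)|\le C_\Sigma\,\alpha^\kappa\qquad(0\le t\le\Sigma/\alpha).
\end{equation}

$(2)$ Suppose that $\cK$ lies in the basin of attraction of a sink $p_*$. Then there is a stable steady solution $F_*\ge0$ with $\|F_*-M_{p_*}\|\le C\alpha^\kappa$, and \eqref{stable} holds for all these $F_0$.

$(3)$ Suppose that $d=1$ and that the only zero of $G$ in $\cP_m$ is a source $p_*\notin\cK$. Then $\pi F(t)$ does not converge, and the set of limit points of $F(t)$ in $\mathcal X$ contains the orbit of a nonconstant time-periodic solution.
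\end{theorem}

\begin{remark}
(1) The threshold $\alpha_0$ depends on $m$, $\Omega$, $\cK$ and the wall data. We prove nothing for accommodation coefficients of order one, or for initial data far from all the Maxwellians \eqref{RLM}.

(2) The steady and periodic solutions satisfy $0\le F\le CW^{-1}$. The weight $\vartheta^\kappa$ serves only to measure their distance from $M_p$.

(3) Velocity inversion, and its link with nearly rigid rotation at small accommodation, is known from numerical and formal asymptotic studies \cite{TBG,AYNG}. Theorem \ref{Main} (4) proves it for the nonlinear equation at every Mach and Knudsen number.
\end{remark}

\subsection{Notations}
We write
\[
L_pg=-2Q(M_p,g)=\nu_pg-K_pg,\qquad \nu_p=\nu[M_p],\qquad K_pg=2Q^+(M_p,g)-M_p\nu[g].
\]
The operator $\Pi_pg=DM_p(\pi g)$ is a projection onto the span of the components of $\chi M_p$.

Given a compact set $\cK\subset\cP$, we choose $\nu_0>0$ with $\nu_p\ge2\nu_0\la v\ra$ for $p$ near $\cK$. We take $\theta$ so small that $M_w$, $M_p$ and the first two $p$-derivatives of $M_p$ are $O(\la v\ra^{-1}W^{-1})$ there. Finally, we require $\kappa\le1/8$ and $C_\Omega\kappa\le\nu_0/4$, with $C_\Omega$ from Lemma \ref{vel}. Constants are uniform in $p\in\cK$ and in $\alpha$.

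\section{Preliminary}
The first lemma controls the number of reflections.

\begin{lemma}[Velocity lemma]\label{vel}
For each $x\in\bar\Omega$, we have $(x,v)\in\cO$ for almost every $v$, and there is a unit vector $e$ with $\vartheta(x,v)\ge c|\hat v\cdot e|$. Trajectories from $z\in\cO$ stay in $\cO$, reflect transversally, and satisfy
\[
\vartheta(Z_s)\ge e^{-C_\Omega|v|s}\vartheta(z),\qquad \#\{k:s_k\le s\}\le Ce^{C_\Omega|v|s}/\vartheta(z).
\]
\end{lemma}
\begin{proof}
The function $\vartheta$ is invariant under reflection. In case $(\mathcal A1)$, take $e=\nabla\xi/|\nabla\xi|$ near the boundary and any $e$ elsewhere. By \cite[Lemmas 1 and 2]{Guo}, applied at unit speed, $\log\vartheta$ is Lipschitz in arc length, and a chord issuing from $(x,v)$ on the boundary has length at least $c|\hat v\cdot n|\ge c'\vartheta$.

In case $(\mathcal A2)$, $c_\Omega\vartheta^2\ge(x_1\hat v_1+x_2\hat v_2)^2$, so we take $e$ radial. Both $\vartheta$ and tangency to the inner cylinder are preserved by the flow, and for each $x$ the tangent velocities form a null set. A chord of the outer cylinder has length at least $c\vartheta$. Any other flight has length at least $R_2-R_1$.

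In both cases the bound on the number of reflections follows after enlarging $C_\Omega$.
\end{proof}

Estimates of the next type were obtained in \cite{Guo} by analyticity and in \cite{KL1,KL2} by computing Jacobians. We use the standard fact that conjugate points of a Hamiltonian flow of this kind are isolated.

\begin{lemma}\label{mix}
For every $\eta>0$ there is $C_\eta$ such that, for all $x\in\bar\Omega$ and all bounded Borel $\varrho\ge0$,
\[
\int_0^\infty\!\!\int e^{-\nu_0s/2}\frac{\la v\ra}{w(x,v)}\,\varrho(s,X_s(x,v))\,dvds\le\eta\sup\varrho+C_\eta\sup_s\int_\Omega\varrho(s,y)dy .
\]
\end{lemma}
\begin{proof}
By compactness it suffices to consider $x$ near a fixed $x_0\in\bar\Omega$. Let $(x_0,v)\in\cO$, and let $s>0$ not be a reflection time. By transversality, $Z_s$ is smooth in $(s,x,v)$ near this point, up to the boundary in $x$. It is also symplectic. Hence $A=\partial_vX_s$ and $B=\partial_vV_s$ have no common kernel, and $A^TB$ is symmetric. It follows that $|(A-iB)y|^2=|Ay|^2+|By|^2>0$ for $y\in\mathbb C^3\setminus\{0\}$. Thus the polynomial $\sigma\mapsto\det(A-\sigma B)$ is not identically zero. On a free flight $\partial_vX_{s+\sigma}=A-\sigma B$. Therefore $\det\partial_vX_s(x_0,v)\ne0$ on an open set of $(s,v)$ of full measure.

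By Lemma \ref{vel}, the density $e^{-\nu_0s/2}\la v\ra/w$ is bounded in $L^2(dsdv)$ and has small tails, uniformly in $x$. So there is a compact subset of that open set whose complement has mass at most $\eta$ for every $x$. Cover it by finitely many boxes on which, for $x$ near $x_0$, the density is bounded and $v\mapsto X_s(x,v)$ is injective with Jacobian bounded away from zero. Changing variables in each box proves the lemma.
\end{proof}

The gain of velocity weight in the next lemma is similar to that in \cite{DHWY}.

\begin{lemma}\label{coll}
At each $x\in\bar\Omega$, and for every $\eta>0$,
\begin{align}
|Q^+(f,g)|&\le CW^{-1}\|f\|\|g\|,\qquad |Q(f,g)|\le C\la v\ra w^{-1}\|f\|\|g\|,\label{c1}\\
|K_pg|&\le CW^{-1}\sup\big(W\vartheta^{2\kappa}|g|\big)\le CW^{-1}\|g\|,\label{c2}\\
|K_pg|&\le\la v\ra W^{-1}\Big(\eta\|g\|+C_\eta\int|g|\,dv\Big).\label{c3}
\end{align}
\end{lemma}
\begin{proof}
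Put $\psi=(\la v\ra/|v\cdot e|)^\kappa$, so that $\vartheta^{-\kappa}\le C\psi$. Conservation of energy gives
\[
\frac{W(v)}{W(v')W(v_*')}\le2e^{-\theta|v_*|^2}\big(\la v'\ra^{-3}+\la v_*'\ra^{-3}\big),\qquad\la v'\ra\le\la v\ra\la v_*\ra .
\]
For fixed $v,v_*$, the points $v'$ and $v_*'$ are uniformly distributed on a sphere $S$ of diameter $|v-v_*|$. The part of $S$ in any ball of radius $b$ has area at most $4\pi b^2$, so $\int_S\la v'\ra^{-3}dS\le C$. Hence
\[
WQ^+(W^{-1},W^{-1})\le C\int\frac{e^{-\theta|v_*|^2}}{|v-v_*|}dv_*\le\frac C{\la v\ra}.
\]
Also, $v'\cdot e$ is uniformly distributed on an interval of length $|v-v_*|$. Since $4\kappa\le1/2$,
\[
WQ^+(W^{-1}\psi^4,W^{-1})\le C\int e^{-\theta|v_*|^2}(\la v\ra\la v_*\ra)^{4\kappa}|v-v_*|^{1-4\kappa}dv_*\le C\la v\ra .
\]
The Cauchy--Schwarz inequality now gives $Q^+(W^{-1}\psi^2,W^{-1})\le CW^{-1}$. Clearly $\nu[W^{-1}\psi^2]\le C\la v\ra$. With $2\psi(v')\psi(v_*')\le\psi(v')^2+\psi(v_*')^2$ and the symmetry of $Q^+$, we obtain \eqref{c1} and \eqref{c2}.

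For $|v|$ large in terms of $\eta$, \eqref{c3} follows from \eqref{c2}. For bounded $v$, Carleman's representation gives $|Q^+(M_p,g)|\le C\int|g(v')||v-v'|^{-1}dv'$, because the integrals of $M_p$ over planes are bounded. The region $|v-v'|<b$ contributes at most $Cb^{1/2}\|g\|$, and the rest at most $Cb^{-1}\int|g|$. For $\nu[g]$ we split into large and bounded $v_*$.
\end{proof}

Let $\cH=L^2(M_p^{-1}dxdv)$. At each $x$, let $P$ be the orthogonal projection onto the span of $M_p$, $vM_p$, $|v|^2M_p$. The following is the observation of \cite{KY}.

\begin{lemma}[Positivity of $L_p$]\label{pos}
The operator $K_p$ is bounded on $\cH$, and $(L_pg,g)_\cH\ge c\|(I-P)g\|_\cH^2$.
\end{lemma}
\begin{proof}
At fixed $x$, the substitution $v=u(x)+\sqrt T\,\tilde v$ turns $L_p$ into $\rho(x)\sqrt T$ times the operator linearized at the standard Maxwellian. For that operator both facts are classical \cite{CIP}. The factor $\rho\sqrt T$ is bounded above and below.
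\end{proof}

We finally consider the damped transport problem
\begin{equation}\label{T}
(\partial_t+v\cdot\nabla_x+\tilde\nu)g=h,\qquad g=(1-\alpha a)g\circ R+\alpha a\ell\ \text{ on }\gamma_-,\qquad g(0)=g_0,
\end{equation}
with $\nu_0\la v\ra\le\tilde\nu\le C\la v\ra$. Its solution is
\begin{equation}\label{rep}
g(t,z)=A(t)g_0(Z_t)+\int_0^tA(s)h(t-s,Z_s)ds+\sum_{s_k<t}A(s_k)\,\alpha a(X_{s_k})\,\ell(t-s_k,Z_{s_k}),
\end{equation}
where $A(s)=\exp\big(-\int_0^s\tilde\nu(t-s',Z_{s'})ds'\big)\prod_{s_k<s}(1-\alpha a(X_{s_k}))$.

\begin{lemma}\label{tr}
If $\ell=0$, then
\begin{equation}\label{t1}
w|g(t,z)|\le e^{-3\nu_0t/4}\|g_0\|+\int_0^te^{-3\nu_0\la v\ra s/4}(w|h|)(t-s,Z_s)\,ds .
\end{equation}
If $g_0=h=0$ and $|\ell|\le e^{-bt}W^{-1}\vartheta^{-i\kappa}$, with $0\le b\le\nu_0/4$ and $i\in\{0,1\}$, then
\begin{equation}\label{t2}
|g|\le Ce^{-bt}W^{-1}\vartheta^{-i\kappa}\min\{1,\alpha^\kappa\vartheta^{-\kappa}\}.
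\end{equation}
\end{lemma}
\begin{proof}
The weight $W$ is constant along trajectories, and $\vartheta^{-\kappa}(Z_s)\le e^{\nu_0\la v\ra s/4}\vartheta^{-\kappa}(z)$. This gives \eqref{t1}. It also reduces \eqref{t2} to a bound on $\sum_k\beta_ke^{-\nu_0\la v\ra s_k/2}$, where $\beta_k=\alpha a(X_{s_k})\prod_{l<k}(1-\alpha a(X_{s_l}))$. By Lemma \ref{vel},
\[
\sum_{s_k\le s}\beta_k\le\min\big\{1,\alpha\#\{k:s_k\le s\}\big\}\le\min\big\{1,C\alpha^\kappa e^{\nu_0\la v\ra s/4}\vartheta^{-\kappa}(z)\big\}.
\]
Integrate this inequality against $\frac12\nu_0\la v\ra e^{-\nu_0\la v\ra s/2}ds$.
\end{proof}

By \eqref{c2} and \eqref{t1}, problem \eqref{T} with $L_p$ in place of $\tilde\nu$ is a Volterra equation in $\mathcal X$. It has a unique solution, given by the Neumann series. For $\alpha=0$ and $h=0$ we denote the solution by $S_p(t)g_0$. This semigroup conserves $\pi$ and fixes the range of $\Pi_p$.

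\section{$L^2$ decay theory}
Elements of $\mathcal X$ need not belong to $\cH$. We therefore state the result of this section in $L^1$.

\begin{theorem}\label{L2}
Let $g(t)=S_p(t)g_0$ with $p\in\cK$. Then $\|g(t)\|_{L^1}\le C\|g_0\|$. Moreover, for each $\Lambda$, $\|g(t)\|_{L^1}\to0$ as $t\to\infty$, uniformly over $p\in\cK$ and over solutions with $\pi g_0=0$ and $\sup_t\|g(t)\|\le\Lambda$.
\end{theorem}

The proof follows the contradiction scheme of \cite{Guo,KY}. Here the bound $\Lambda$ rules out concentration at the boundary.

\subsection{Removal of the tails}
We use a splitting in the manner of \cite{Caf,GMM}. Let $g_1$ solve
\[
(\partial_t+v\cdot\nabla_x+\nu_p)g_1=\mathbf 1_{|v|>N}K_pg_1,\qquad g_1(0)=g_0,
\]
with specular reflection. By \eqref{c2} and \eqref{t1}, the quantity $Y=\sup_{s\le t}e^{\nu_0s/4}\|g_1(s)\|$ satisfies $Y\le\|g_0\|+CY/N$. Fixing $N$ large, we get $\|g_1(t)\|\le2e^{-\nu_0t/4}\|g_0\|$.

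The remainder $g_2=g-g_1$ vanishes at $t=0$ and solves
\[
(\partial_t+v\cdot\nabla_x+L_p)g_2=h:=\mathbf 1_{|v|\le N}K_pg_1,\qquad\|h(t)\|_\cH\le Ce^{-\nu_0t/4}\|g_0\| .
\]
The specular flow preserves $M_p$ and Lebesgue measure, and $K_p$ is bounded on $\cH$. So the Neumann series for $g_2$ converges in $\cH$ as well. Integrating $g_2^2/M_p$ along trajectories and using Lemma \ref{pos}, we obtain for $s\le t$
\begin{equation}\label{en}
\|g_2(t)\|_\cH\le\|g_2(s)\|_\cH+Ce^{-\nu_0s/4}\|g_0\|,\qquad\int_0^\infty\|(I-P)g_2\|_\cH^2dt\le C\|g_0\|^2 .
\end{equation}
The first assertion of Theorem \ref{L2} follows.

\subsection{Compactness}
Suppose that the second assertion fails. Then there are $p_l\to p$, $t_l\to\infty$ and solutions $g^l$ as in the theorem with $\|g_2^l(t_l)\|_\cH\ge\varepsilon>0$. By \eqref{en} we can choose $\tau_l\in[t_l/2,t_l-1]$ with
\[
\int_{\tau_l}^{\tau_l+1}\|(I-P)g_2^l\|_\cH^2dt\to0 .
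\]
On $(0,1)$, the functions $Y_l(t)=g^l(\tau_l+t)$ and $(\partial_t+v\cdot\nabla_x)Y_l=-L_{p_l}Y_l$ are bounded in $L^2_{t,x,v}$. By the averaging lemma \cite{GLPS}, averages of $Y_l$ against compactly supported smooth functions of $v$ are then precompact in $L^2_{\rm loc}((0,1)\times\Omega)$. Since $|Y_l|\le\Lambda/w$, the moments of $Y_l$ against $1,v,|v|^2$ are bounded and have uniformly small tails. Along a subsequence they therefore converge in $L^2((0,1)\times\Omega)$.

We also have $g_1^l(\tau_l+\cdot)\to0$ in $\mathcal X$. Hence $Y_l$ converges in $L^1$ to
\[
Y=\varphi M_p,\qquad\varphi=\mathsf a(t,x)+\mathsf b(t,x)\cdot v+\mathsf c(t,x)|v|^2,
\]
and $L_{p_l}Y_l\to0$ when tested against bounded functions of compact support in $v$. Furthermore $\pi Y=0$. If $\varphi=0$, then $\int_{\tau_l}^{\tau_l+1}\|g_2^l\|_\cH^2dt\to0$, which contradicts the first inequality in \eqref{en}. It remains to show that $\varphi=0$.

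\subsection{Identification of the limit}
Since $v\cdot\nabla_xM_p=0$, the function $\varphi$ solves the free transport equation. Thus
\[
\nabla\mathsf c=0,\qquad\tfrac12(\nabla\mathsf b+\nabla\mathsf b^T)=-\partial_t\mathsf c\,I,\qquad\partial_t\mathsf b=-\nabla\mathsf a,\qquad\partial_t\mathsf a=0 .
\]
So $\mathsf b$ is affine in $t$ and in $x$, and $\mathsf a,\mathsf c$ are polynomials. Test the equation for $Y_l$ with $\phi(t,x)\phi_1(|v|)$, where $\phi$ need not vanish on $\partial\Omega$. There is no boundary term, by specular reflection. In the limit we get $\int\phi_1\varphi M_p\,v\cdot n\,dv=0$ on $\partial\Omega$. As $M_p\circ R=M_p$, this means $\mathsf b\cdot n=0$.

The divergence theorem now gives $\partial_t\mathsf c=0$, so $\mathsf b(t)\in\mathcal R$. Then $\nabla\mathsf a=-\partial_t\mathsf b$ is tangent and divergence free, whence $\int|\nabla\mathsf a|^2=0$. Therefore $\varphi=\zeta\cdot\chi$ with $\zeta$ constant. Finally $\iint\varphi^2M_p=\zeta\cdot\pi Y=0$. This proves Theorem \ref{L2}.\qed

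\section{$L^\infty$ decay theory}
\begin{theorem}\label{Linf}
There are $C_0$ and $b\in(0,\nu_0/4]$ such that $\|S_p(t)g_0\|\le C_0e^{-bt}\|g_0\|$ whenever $p\in\cK$ and $\pi g_0=0$.
\end{theorem}

We first bound the norm of $\mathcal X$ by the $L^1$ norm, using two applications of Duhamel's formula as in \cite{Guo,KY}.

\begin{lemma}\label{boot}
The function $g(t)=S_p(t)g_0$ satisfies
\[
\|g(t)\|\le Ce^{-\nu_0t/4}\|g_0\|+C\sup_{s\le t}e^{-\nu_0(t-s)/4}\|g(s)\|_{L^1}.
\]
\end{lemma}
\begin{proof}
Put $\tilde g=e^{\nu_0t/4}g$ and $\varrho=\int|\tilde g|dv$. All suprema below are over a fixed finite time interval. Let $N=\sup_t\|\tilde g(t)\|$, so that $\varrho\le CN$. By \eqref{c3} and \eqref{t1}, for every $\eta>0$,
\begin{equation}\label{duh}
w|\tilde g(t,z)|\le\|g_0\|+C\eta N+C_\eta\int_0^t\la v\ra e^{-\nu_0\la v\ra s/2}\varrho(t-s,X_s)\,ds .
\end{equation}
A fixed small $\eta$ gives $N\le C\|g_0\|+C\sup\varrho$.

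Next integrate \eqref{duh} against $w^{-1}dv$ and apply Lemma \ref{mix} with a parameter $\eta'$. This gives
\[
\sup\varrho\le C\|g_0\|+C(\eta+C_\eta\eta')N+C_{\eta,\eta'}\sup_t\|\tilde g(t)\|_{L^1}.
\]
Choose $\eta$ and then $\eta'$ small, and absorb the term in $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Linf}]
Let $\|g_0\|\le1$ and $\pi g_0=0$. The first part of Theorem \ref{L2} and Lemma \ref{boot} give $\sup_t\|g(t)\|\le\Lambda$ with a uniform $\Lambda$. The second part of Theorem \ref{L2} and Lemma \ref{boot} then give $\|g(t)\|\to0$, uniformly in $p$ and $g_0$. Choose a time at which $\|g(t)\|\le1/2$ and iterate.
\end{proof}

We now let the wall accommodate. The solution operator is not close to $S_p(t)$ in operator norm, but the discrepancy decays in time.

\begin{proposition}\label{lin}
Let $p\in\cK$, and let $g$ solve \eqref{T} on $[0,\tau]$ with $L_p$ in place of $\tilde\nu$. Suppose that $|h|\le H_1\la v\ra w^{-1}$ and $|\ell|\le H_2W^{-1}$. Then
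\[
\|g(t)-\Pi_pg_0\|\le C_1e^{-bt}\|g_0-\Pi_pg_0\|+C_\tau\big(H_1+\alpha^\kappa H_2+\alpha^\kappa\|g_0\|\big),
\]
where $C_1$ does not depend on $\tau$.
\end{proposition}
\begin{proof}
If $g_0=0$, the estimate follows from Lemma \ref{tr} with $i=0$, from \eqref{c2}, and from Gronwall's inequality. In general, subtracting $\Pi_pg_0$ from $g$ replaces $\ell$ by $\ell-\Pi_pg_0$, and $|\Pi_pg_0|\le CW^{-1}\|g_0\|$. By linearity, it remains to treat the case $\pi g_0=0$, $h=\ell=0$.

Put $g'=S_p(t)g_0$. Then $g-g'$ solves the same problem with zero initial data and $\ell=-g'\circ R$. Let the grazing layer $g''$ solve the pure transport problem \eqref{T} with $\tilde\nu=\nu_p$, this $\ell$, and zero initial data and source. By Theorem \ref{Linf} and \eqref{t2} with $i=1$,
\[
\|g''(t)\|\le Ce^{-bt}\|g_0\|,\qquad|g''|\le C\alpha^\kappa\|g_0\|W^{-1}\vartheta^{-2\kappa}.
\]
By \eqref{c2}, $|K_pg''|\le C\alpha^\kappa\|g_0\|W^{-1}$. The function $g-g'-g''$ has zero initial data, $\ell=0$ and source $K_pg''$. So the first case applies to it.
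\end{proof}

\section{Nonlinear dynamics}
Fix $\tau\ge1$ with $C_1e^{-b\tau}\le1/4$. From now on constants may depend on $\tau$. For a solution $F$ we write $p=\pi F$ and $f=F-M_p$. Since $\cB$ is bounded on $\mathcal X$, \eqref{bal} gives
\begin{equation}\label{ode}
\dot p=\alpha\big(G(p)+O(\|f\|)\big).
\end{equation}
For two solutions $F,F'$ of the same mass we put $q=p-p'$ and $y=\|f-f'\|$. Here the prime labels the second solution.

\subsection{One time step}
\begin{proposition}\label{step}
There are $\delta_0,\alpha_0,C_2>0$ with the following property. If $\alpha\le\alpha_0$, $p(0)\in\cK$ and $\|f(0)\|\le\delta_0$, then there is a solution on $[0,\tau]$, unique in a fixed ball around $M_{p(0)}$, and
\begin{equation}\label{s1}
\sup_{t\le\tau}\|f(t)\|\le C_2(\|f(0)\|+\alpha^\kappa),\qquad\|f(\tau)\|\le\tfrac12\|f(0)\|+C_2\alpha^\kappa .
\end{equation}
It is nonnegative if $F(0)$ is. For two such solutions, put $\epsilon=|q(0)|+\|f(0)\|+\|f'(0)\|+\alpha^\kappa$. Then
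\begin{align}
\sup_{t\le\tau}\|F(t)-F'(t)\|&\le C_2\big(y(0)+|q(0)|\big),\label{s2}\\
y(\tau)&\le\tfrac12y(0)+C_2\epsilon|q(0)|,\label{s3}\\
\big|q(\tau)-q(0)-\alpha\tau DG(p(0))q(0)\big|&\le C_2\alpha\big(y(0)+\epsilon|q(0)|\big).\label{s4}
\end{align}
\end{proposition}
\begin{proof}
Write $p_0=p(0)$ and $M=M_{p_0}$. The function $g=F-M$ must solve the problem of Proposition \ref{lin} with
\[
h=Q(g,g),\qquad\ell=M_wJ[g]+M_wJ[M]-M,\qquad\Pi_{p_0}g(0)=0 .
\]
By that proposition and \eqref{c1}, the associated map has Lipschitz constant $C(N+\alpha^\kappa)$ on the ball $\sup_t\|g\|\le N$. It sends $0$ to a function of size $C(\|f(0)\|+\alpha^\kappa)$. So it has a unique fixed point in a small ball, and
\[
\|g(t)\|\le C_1e^{-bt}\|f(0)\|+C(\|f(0)\|^2+\alpha^\kappa).
\]
Since $|p(t)-p_0|\le C\alpha$, this gives \eqref{s1}.

Let $F(0)\ge0$. As $g$ is small, $\nu[F]\ge\nu_0\la v\ra$. Apply \eqref{rep} to $F$ with $\tilde\nu=\nu[F]$, and use $Q^+(F,F)\ge-2Q^+(F_+,F_-)$ and $J[F]\ge-J[F_-]$. By \eqref{c1} and Lemma \ref{tr}, the function $N(t)=\sup_{s\le t}\|F_-(s)\|$ satisfies $N(t)\le C\int_0^tN+C\alpha^\kappa N(t)$. Hence $F_-=0$.

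For two solutions, suppose first that $|q(0)|\le\delta_1$, a small constant. The difference $g=F-F'$ solves the problem of Proposition \ref{lin} with $h=Q(F+F'-2M,g)$ and $\ell=M_wJ[g]$. We have
\[
\|F+F'-2M\|\le C\epsilon,\qquad\Pi_{p_0}g(0)=DM_{p_0}q(0),\qquad\|g(0)-\Pi_{p_0}g(0)\|\le y(0)+C|q(0)|^2 .
\]
For small $\epsilon$ we first obtain \eqref{s2}, and then
\begin{equation}\label{diff}
\|g(t)-DM_{p_0}q(0)\|\le C_1e^{-bt}y(0)+C\epsilon\big(y(0)+|q(0)|\big).
\end{equation}
Since $\dot q=\alpha\cB[g]$ and $\cB[DM_{p_0}q(0)]=DG(p_0)q(0)$, \eqref{s4} follows. By Taylor's formula,
\[
\|M_{p(\tau)}-M_{p'(\tau)}-DM_{p_0}q(0)\|\le C\epsilon\big(y(0)+|q(0)|\big).
\]
Together with \eqref{diff} this gives \eqref{s3}, if $\delta_0,\delta_1,\alpha_0$ are small.

If $|q(0)|>\delta_1$, then \eqref{s2}--\eqref{s4} follow from \eqref{s1} and \eqref{ode} by enlarging $C_2$.
\end{proof}

\subsection{Global existence}
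\begin{lemma}\label{Lyap}
The function $V(p)=\iint M_p(\log M_p+\frac12|v|^2)$ has compact sublevel sets in $\cP_m$, and $DV\cdot G<0$ outside a compact set.
\end{lemma}
\begin{proof}
The weights $\rho$ and $j$ are increasing functions of $|u(x)|^2$. By Chebyshev's inequality, the mean of $|u|^2$ with respect to $\rho\,dx$ or $aj\,dS$ is at least its mean with respect to $dx$ or $a\,dS$. Each of the latter is the square of a norm on $\mathcal R$, since a nonzero rigid motion vanishes at most on a line. Jensen's inequality for $\int\rho\log\rho$ now gives
\[
V\ge\tfrac32m(T-\log T)+c|u|_{\mathcal R}^2-C,
\]
which proves the first claim. From \eqref{G},
\begin{align*}
DV\cdot G&=\int_{\partial\Omega}aj\Big(2-\frac{2T_w+\frac12|u-u_w|^2}{T}+2(T_w-T)+\tfrac12(|u_w|^2-|u|^2)\Big)dS\\
&\le\Big(C-\frac cT-2T-c|u|_{\mathcal R}^2\Big)\int_{\partial\Omega}aj\,dS .\qedhere
\end{align*}
\end{proof}

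\begin{proof}[Proof of Theorem \ref{Red} $(1)$]
Choose $c_1$ so that $\cK\subset\cK_1=\{V\le c_1\}$ and $DV\cdot G<0$ on $\{V\ge c_1\}$. Choose $\theta,\kappa$ and apply Proposition \ref{step} for the compact set $\{V\le c_1+1\}$.

By \eqref{ode}, $p(t)$ cannot leave $\cK_1$ while $\|f\|$ is small. By induction, \eqref{s1} gives $\|f(l\tau)\|\le2^{-l}\|f(0)\|+2C_2\alpha^\kappa$ for all $l$. This proves global existence and \eqref{tube}. Uniqueness and positivity hold step by step. Finally, \eqref{avg} follows from \eqref{ode}, \eqref{tube} and Gronwall's inequality.
\end{proof}

We may assume that $\|f(t)\|\le\delta_0$ for all $t$, so that Proposition \ref{step} applies from any starting time.

\subsection{Steady states}
\begin{proof}[Proof of Theorem \ref{Red} $(2)$]
We may assume that $\cK$ contains a neighborhood of $p_*$. Choose a Euclidean norm on the tangent space of $\cP_m$, and $\gamma>0$, such that $DG(p)q\cdot q\le-\gamma|q|^2$ on a ball $B_\varrho$ around $p_*$.

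Consider two solutions with $p,p'\in B_\varrho$ and $\|f\|,\|f'\|\le\varrho$ for all times. Let $q_l,y_l$ be the values at time $l\tau$. Since $\epsilon\le C\varrho+\alpha^\kappa$, \eqref{s3} and \eqref{s4} show that $E_l=|q_l|+4C_2\alpha y_l$ satisfies
\[
E_{l+1}\le\big(1-\tfrac12\alpha\tau\gamma+C\alpha\epsilon\big)|q_l|+3C_2\alpha y_l\le\big(1-\tfrac14\alpha\tau\gamma\big)E_l,
\]
if $\varrho$ is fixed small enough and $\alpha$ is small. Inserting this bound into \eqref{s3} and \eqref{s2}, we get
\begin{equation}\label{contr}
\|F(t)-F'(t)\|\le Ce^{-\lambda\alpha t}\|F(0)-F'(0)\| .
\end{equation}

Inside $B_\varrho$, \eqref{ode} gives $\frac d{dt}|p-p_*|\le\alpha(-\gamma|p-p_*|+C\|f\|)$. Thus, for small $\delta$ and $\alpha$, a solution that reaches $B_{\varrho/2}$ stays in $B_\varrho$, and $\limsup|p-p_*|\le C\alpha^\kappa$.

Apply \eqref{contr} to the solution $F$ starting at $M_{p_*}$ and to $F(\cdot+s)$, $0\le s\le1$. It follows that $F(t)$ converges in $\mathcal X$. By \eqref{s2} the limit $F_*$ is steady. It is nonnegative, and $\|F_*-M_{p_*}\|\le C\alpha^\kappa$.

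If $p(0)\in B_{\varrho/2}$, then \eqref{contr} gives \eqref{stable}. Otherwise $\|F_0-F_*\|$ is bounded below. By \eqref{avg}, $p(t)$ reaches $B_{\varrho/2}$ before a time $\Sigma/\alpha$, with $\Sigma$ uniform on $\cK$. So \eqref{stable} holds with a larger constant.
\end{proof}

\subsection{Periodic solutions}
We embed the limit set in a plane, a device due to R.~A.~Smith \cite{Smith}.

\begin{proof}[Proof of Theorem \ref{Red} $(3)$]
In a suitable Euclidean norm, $G$ points strictly outward on small circles around $p_*$. By \eqref{ode}, $p(t)$ therefore stays in a compact set $\cK_2\subset\cK_1\setminus\{p_*\}$ independent of $\alpha$. On $\cK_2$ we have $|G|\ge c>0$.

For any two solutions of this kind, iteration of \eqref{s3} gives
\begin{equation}\label{mem}
y(t)\le C2^{-N}+C\sum_{l=1}^N2^{-l}|q(t-l\tau)|,
\end{equation}
provided that both are defined on $[t-N\tau,t]$. Let $t_i\to\infty$. By the Arzel\`a--Ascoli theorem, a subsequence of $p(t_i+\cdot)$ converges locally uniformly on $\R$. By \eqref{mem}, $F(t_i+\cdot)$ is then Cauchy in $\mathcal X$, locally uniformly in time. So the set $\Gamma$ of limit points of $F(t)$ is nonempty and closed. Each of its points lies on a solution defined on all of $\R$, with values in $\Gamma$ and with $\|f\|\le C\alpha^\kappa$.

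Take two such solutions and put $U=\sup_{l\ge0}(2/3)^l|q(-l\tau)|<\infty$. Letting $N\to\infty$ in \eqref{mem} gives $y(-l\tau)\le C(3/2)^lU$. Then \eqref{s4} gives
\[
|q(-l\tau)|\le|q(0)|+C\alpha\sum_{i=1}^l\big(y(-i\tau)+|q(-i\tau)|\big)\le|q(0)|+C\alpha(3/2)^lU .
\]
Hence $U\le2|q(0)|$ for small $\alpha$, and $\|F(0)-F'(0)\|\le C|q(0)|$. Thus $\pi$ is a bi-Lipschitz map of $\Gamma$ onto a compact subset of the two-dimensional set $\cP_m$.

On $\pi\Gamma$, the function $p(t)$ solves $\dot p=\alpha\cB[(\pi|_\Gamma)^{-1}p]$. This vector field is Lipschitz. It equals $\alpha(G+O(\alpha^\kappa))$, so it has no zero on $\pi\Gamma$. Extend it to a Lipschitz field on the plane. By the Poincar\'e--Bendixson theorem, $\pi\Gamma$ contains a nonconstant periodic orbit. Its preimage in $\Gamma$ is a periodic solution. Since $\pi\Gamma$ is not a point, $\pi F(t)$ does not converge.
\end{proof}

For a steady or periodic solution, use \eqref{rep} with $\tilde\nu=\nu[F]$ and send the initial time to $-\infty$. Both $Q^+(F,F)$ and $M_wJ[F]$ are $O(W^{-1})$. This gives the bound $F\le CW^{-1}$ stated in the introduction.

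\appendix
\section{Proof of Theorem \ref{Main}}
By Theorem \ref{Red}, it suffices to study the zeros of $G$.

\subsection{Large wall data}
If $d=0$, the reduced equation is $\frac32m\dot T=2(T_*-T)\int aj\,dS$. So $T_*$ is a sink that attracts all of $\cP_m$.

Let $u_w=0$ and $d\in\{1,3\}$. Write $u=\varpi\times x$, with the origin at the centroid. Let $\mathsf L$ be the angular momentum, taken along the axis if $d=1$. By symmetry $\mathsf L$ is a positive multiple of $\varpi$, and \eqref{G} gives $\varpi\cdot\dot{\mathsf L}=-\int aj|u|^2dS$. Orbits are precompact by Lemma \ref{Lyap}, so $u\to0$ exponentially. The energy equation then gives $T\to T_*$. The linearization at this point is block triangular. Its blocks are a negative definite matrix for $\mathsf L$ and a negative number for the energy. This proves (3), and shows that the basin is all of $\cP_m$.

\subsection{Rotation about one axis}
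Assume $d=1$ or $(\mathcal A2)$. Let $u_w=\varpi_w(x)\,e_3\times x$, where $\varpi_w\ge0$ is not identically zero. In case $(\mathcal A2)$, the axial velocity of $M_p$ vanishes at every zero of $G$. It contributes one negative eigenvalue and enters the other equations quadratically. We may therefore take $u=\varpi\,e_3\times x$.

Put $s=\varpi^2/2T$. Let $\la\cdot\ra_s$ be the mean over $\partial\Omega$ with weight $ae^{sr^2}$. Let $I(s)$ be the mean of $r^2$ over $\Omega$ with weight $e^{sr^2}$, so that $I'(s)\ge0$ is its variance. Define
\begin{gather*}
B=\la r^2\ra_s,\qquad\bar\varpi=\frac{\la r^2\varpi_w\ra_s}{B},\qquad\bar T=\big\la T_w+\tfrac14r^2(\varpi_w-\bar\varpi)^2\big\ra_s,\qquad\Phi=\frac{\bar\varpi^2}{2\bar T},\\
A_1=-s\bar\varpi'/\bar\varpi,\qquad A_2=-s\bar T'/\bar T .
\end{gather*}

\begin{lemma}\label{crit}
The zeros of $G$ are the points $(\varpi,T)=(\bar\varpi(s),\bar T(s))$ with $s=\Phi(s)$. Put
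\[
D=1+2A_1-A_2,\qquad N=\tfrac32B(1+2A_1)+sI'(sB+4)+2I(1-A_2).
\]
A zero with $D>0$ is a sink if $N>0$, and a source if $N<0$. Moreover $D=s\frac d{ds}\log(s/\Phi)$.
\end{lemma}
\begin{proof}
The angular momentum and energy per unit mass are $\mathsf l=\varpi I(s)$ and $\mathsf e=\frac32T+\frac12\varpi^2I(s)$. After a positive change of time, \eqref{G} becomes
\[
\dot{\mathsf l}=B(\bar\varpi-\varpi),\qquad\dot{\mathsf e}-\varpi\dot{\mathsf l}=2(\bar T-T)+\tfrac12B(\varpi-\bar\varpi)^2 .
\]
This identifies the zeros. Let $y_1,y_2$ be the variations of $\log\varpi,\log T$ at a zero, and put $y_0=2y_1-y_2$ and $h=s^2I'$. Multiply the two equations by $\varpi/2T$ and $1/T$, and linearize:
\[
sI\dot y_1+h\dot y_0=-sB(y_1+A_1y_0),\qquad\tfrac32\dot y_2-h\dot y_0=-2(y_2+A_2y_0).
\]
This system is $\mathsf M\dot y=-\mathsf Ay$, with
\[
\mathsf M=\begin{pmatrix}sI+2h&-h\\-2h&\frac32+h\end{pmatrix},\qquad
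\mathsf A=\begin{pmatrix}sB(1+2A_1)&-sBA_1\\4A_2&2-2A_2\end{pmatrix}.
\]
We have $\det\mathsf M>0$, $\det\mathsf A=2sBD$ and $\det\mathsf M\cdot\operatorname{tr}(\mathsf M^{-1}\mathsf A)=sN$. The last assertion is immediate from the definitions.
\end{proof}

\subsection{Coaxial cylinders}
Let $a=T_w=1$, and let the cylinders have angular velocities $\varpi_1,\varpi_2$. Put $\Delta=R_2^2-R_1^2$ and $\beta=R_1/R_2$. Let $\omega(s)$ be the weight of the inner cylinder in $\la\cdot\ra_s$, and put $\mu=\omega R_1^2/B$. Then
\[
\frac\omega{1-\omega}=\beta e^{-s\Delta},\qquad\frac\mu{1-\mu}=\beta^3e^{-s\Delta},\qquad0<\mu<\omega<\tfrac12,
\]
and
\[
\bar\varpi=\mu\varpi_1+(1-\mu)\varpi_2,\qquad\bar T=1+\tfrac14(\varpi_1-\varpi_2)^2B\mu(1-\mu).
\]
Since $B(1-\mu)=R_2^2(1-\omega)$, differentiation gives
\[
A_2=s\Delta(1-\mu-\omega)(1-1/\bar T).
\]

\begin{proof}[Proof of $(1)$]
Here $\varpi_1=0$, so $A_1=-s\Delta\mu$. Each of $D$, $1+2A_1$ and $1-A_2$ exceeds $1-s\Delta$. Hence every root of $s=\Phi(s)$ with $s\Delta\le1$ is a sink. Replacing $\bar T$ by $\bar T-1$ gives
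\[
\Phi(s)<\frac{2(1-\mu)}{B\mu}\le\frac{2e^{s\Delta}}{\beta^3R_1^2}.
\]
For $\beta\ge0.95$ we have $2e(1-\beta^2)<0.54<\beta^5$, so $\Phi(1/\Delta)<1/\Delta$. As $\Phi(0)>0$, there is a root in $(0,1/\Delta)$. On this interval $\mu$ is bounded below, so the temperature of this sink is at least $c\varpi_2^2$.

On the interval $[\varpi_2^2/4,\varpi_2^2/2]$ we have $\mu\le e^{-\Delta\varpi_2^2/4}$. As $\varpi_2\to\infty$, it follows that $\bar T\to1$, $A_1\to0$, $A_2\to0$ and $2\Phi/\varpi_2^2\to1$, uniformly on the interval. Also $\Phi<\varpi_2^2/2$. So for large $\varpi_2$ the interval contains a root, and this root is a sink. Apply Theorem \ref{Red} (2) to each of the two sinks.
\end{proof}

\begin{proof}[Proof of $(4)$]
Here $\varpi_2=0$, so $A_1=s\Delta(1-\mu)\ge A_2$ and $D>0$ for all $s$. As $\Phi$ is positive and bounded, there is exactly one root. Since $B\ge R_2^2/2$, it satisfies
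\[
s\Delta<\frac{2\mu\Delta}{B(1-\mu)}\le4\beta^3(1-\beta^2)<1 .
\]
Thus $A_2<1$, and the zero is a sink. The norm of $\mathcal X$ controls velocity moments at every $x\in\bar\Omega$. So Theorem \ref{Red} (2) gives the stated velocity profile.
\end{proof}

\subsection{Oscillations}
\begin{proof}[Proof of $(2)$]
We construct data for which $G$ has a single zero, which is a source with $\varpi>0$. Theorem \ref{Red} (3) then applies, since a Maxwellian at rest has $\varpi=0$.

\emph{Step 1: two circles.} Replace $a\,dS$ for the moment by equal masses on two circles of $\partial\Omega$, with $r^2=\varepsilon/2$ and $r^2=\varepsilon$. Give them angular velocities $\zeta_1/\sqrt\varepsilon$ and $\zeta_2/\sqrt\varepsilon$, and temperatures $1+\Theta$ and $1$. Put
\[
\sigma=\varepsilon s,\qquad\omega=\frac1{1+e^{\sigma/2}},\qquad\mu=\frac\omega{2-\omega}.
\]
Then $B=\varepsilon(1-\omega/2)$ and
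\[
\sqrt\varepsilon\,\bar\varpi=\zeta_2+(\zeta_1-\zeta_2)\mu,\qquad\bar T=1+\Theta\omega+\tfrac14(\zeta_1-\zeta_2)^2(1-\omega/2)\mu(1-\mu).
\]
As functions of $\sigma$, the quantities $\varepsilon\Phi$, $A_1$ and $A_2$ do not depend on $\varepsilon$.

When $\zeta_1=\zeta_2$, we have $A_2=-\Theta\sigma\omega'/(1+\Theta\omega)$. So $A_2\le1$ exactly when $-\Theta(\sigma\omega)'\le1$. The function $-(\sigma\omega)'$ attains a positive maximum $1/\Theta_0$ at some $\sigma_0>0$. For $\Theta=\Theta_0$, the resulting function $A_2^0$ is at most $1$, with equality at $\sigma_0$.

Now take $\Theta=\Theta_0+\eta^3$ and $\zeta_1=(1+\eta^2)\zeta_2$ with $\eta>0$ small. The condition $\varepsilon\Phi=\sigma_0$ at $\sigma=\sigma_0$ is linear in $\zeta_2^2$. It determines $\zeta_2>0$, with a positive limit as $\eta\to0$. The values of $\varepsilon\Phi$ lie in a compact subinterval of $(0,\infty)$ independent of $\eta$. On this interval
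\[
A_1\ge c\eta^2,\qquad A_2=A_2^0+\eta^3\frac{\sigma|\omega'|}{(1+\Theta_0\omega)^2}+O(\eta^4).
\]
Fix $\eta$ small. Then $D>0$ on the interval, so $\sigma_0$ is the only root, and $A_2(\sigma_0)>1$.

\emph{Step 2: the sign of $N$.} Let $R_0=\max_{\bar\Omega}r$. By convexity, the subset of $\Omega$ where $R_0^2-r^2<1/s$ has volume at least $cs^{-3}$ for large $s$. Under the normalized weight $e^{sr^2}dx$, the set where $R_0^2-r^2>6s^{-1}\log s$ therefore has probability $O(s^{-3})$. Hence $I(s)\to R_0^2$ and $sI'(s)\to0$ as $s\to\infty$. At $s=\sigma_0/\varepsilon$ we have $B\to0$ as $\varepsilon\to0$, while $sB$ is constant. Thus
\[
N\to2R_0^2\big(1-A_2(\sigma_0)\big)<0 .
\]
Fix $\varepsilon$ so small that $N<0$.

\emph{Step 3: smooth data.} Choose smooth positive functions $\varpi_w,T_w$ of $r^2$ taking the above values on the two circles. Choose smooth profiles $0<a\le1$ whose normalized measures $a\,dS$ converge weakly to the measure of Step 1. The corresponding functions $\Phi$ take values in one compact subinterval of $(0,\infty)$. On it, $B$, $\bar\varpi$ and $\bar T$ converge in $C^1$. The limiting equation $s=\Phi(s)$ has a single root, which is simple. So, far enough along the sequence, there is a single root, and it has $D>0$ and $N<0$. By Lemma \ref{crit} it is a source.
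\end{proof}

\begin{thebibliography}{99}
\bibitem{AYNG} Aoki, K., Yoshida, H., Nakanishi, T., Garcia, A.L.: Inverted velocity profile in the cylindrical Couette flow of a rarefied gas. Phys. Rev. E {\bf 68} (2003), 016302.
\bibitem{AEMN} Arkeryd, L., Esposito, R., Marra, R., Nouri, A.: Stability for Rayleigh--Benard convective solutions of the Boltzmann equation. Arch. Ration. Mech. Anal. {\bf 198} (2010), 125--187.
\bibitem{AN0} Arkeryd, L., Nouri, A.: $L^1$ solutions to the stationary Boltzmann equation in a slab. Ann. Fac. Sci. Toulouse Math. (6) {\bf 9} (2000), 375--413.
\bibitem{AN1} Arkeryd, L., Nouri, A.: The stationary nonlinear Boltzmann equation in a Couette setting with multiple, isolated $L^q$-solutions and hydrodynamic limits. J. Stat. Phys. {\bf 118} (2005), 849--881.
\bibitem{AN2} Arkeryd, L., Nouri, A.: On a Taylor--Couette type bifurcation for the stationary nonlinear Boltzmann equation. J. Stat. Phys. {\bf 124} (2006), 401--443.
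\bibitem{Caf} Caflisch, R.E.: The fluid dynamic limit of the nonlinear Boltzmann equation. Comm. Pure Appl. Math. {\bf 33} (1980), 651--666.
\bibitem{CELMM} Carlen, E., Esposito, R., Lebowitz, J.L., Marra, R., Mouhot, C.: Uniqueness of the non-equilibrium steady state for a 1d BGK model in kinetic theory. Acta Appl. Math. {\bf 169} (2020), 99--124.
\bibitem{CIP} Cercignani, C., Illner, R., Pulvirenti, M.: The Mathematical Theory of Dilute Gases. Springer, 1994.
\bibitem{CZ} Chang, Z., Zhong, M.: Non-isothermal plane Couette flow for the Boltzmann equation in three dimensions. arXiv:2611.08159.
\bibitem{DHWY} Duan, R., Huang, F., Wang, Y., Yang, T.: Global well-posedness of the Boltzmann equation with large amplitude initial data. Arch. Ration. Mech. Anal. {\bf 225} (2017), 375--424.
\bibitem{DHWZ} Duan, R., Huang, F., Wang, Y., Zhang, Z.: Effects of soft interaction and non-isothermal boundary upon long-time dynamics of rarefied gas. Arch. Ration. Mech. Anal. {\bf 234} (2019), 925--1006.
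\bibitem{DLY} Duan, R., Liu, S., Yang, T.: The Boltzmann equation for plane Couette flow. arXiv:2107.02458.
\bibitem{EGKM} Esposito, R., Guo, Y., Kim, C., Marra, R.: Non-isothermal boundary in the Boltzmann theory and Fourier law. Comm. Math. Phys. {\bf 323} (2013), 177--239.
\bibitem{GLPS} Golse, F., Lions, P.-L., Perthame, B., Sentis, R.: Regularity of the moments of the solution of a transport equation. J. Funct. Anal. {\bf 76} (1988), 110--125.
\bibitem{GMM} Gualdani, M.P., Mischler, S., Mouhot, C.: Factorization of non-symmetric operators and exponential $H$-theorem. M\'em. Soc. Math. Fr. {\bf 153} (2017).
\bibitem{Guo} Guo, Y.: Decay and continuity of the Boltzmann equation in bounded domains. Arch. Ration. Mech. Anal. {\bf 197} (2010), 713--809.
\bibitem{KL1} Kim, C., Lee, D.: The Boltzmann equation with specular boundary condition in convex domains. Comm. Pure Appl. Math. {\bf 71} (2018), 411--504.
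\bibitem{KL2} Kim, C., Lee, D.: Decay of the Boltzmann equation with the specular boundary condition in non-convex cylindrical domains. Arch. Ration. Mech. Anal. {\bf 230} (2018), 49--123.
\bibitem{KY} Kim, C., Yun, S.-B.: The Boltzmann equation near a rotational local Maxwellian. SIAM J. Math. Anal. {\bf 44} (2012), 2560--2598.
\bibitem{Medina} Medina, R.: The Boltzmann equation with non-isothermal Maxwell boundary conditions. arXiv:2604.13572.
\bibitem{Smith} Smith, R.A.: Existence of periodic orbits of autonomous ordinary differential equations. Proc. Roy. Soc. Edinburgh Sect. A {\bf 85} (1980), 153--172.
\bibitem{TBG} Tibbs, K.W., Baras, F., Garcia, A.L.: Anomalous flow profile due to the curvature effect on slip length. Phys. Rev. E {\bf 56} (1997), 2282--2283.
\end{thebibliography}

\end{document}
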